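\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem,fullpage,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\Hur}{\mathsf{H}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\vir}{vir}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Gromov-Witten classes of symmetric products, and Pixton's relations}
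\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Pixton's tautological relations are preserved by Hurwitz correspondences: if such a relation is pulled back along the source map of a space of admissible covers and pushed forward along the target map, the result is again one of Pixton's relations. The group, the genus and the ramification are arbitrary. The proof uses the Gromov-Witten theory of symmetric products. We express the passage from $X$ to $\Sym^dX=[X^d/S_d]$ as an operation on cohomological field theories, and show that it commutes with Givental's group, with no semisimplicity assumption. This also gives a closed formula for the Gromov-Witten classes of $\Sym^dX$, in every genus, whenever $X$ has semisimple quantum cohomology.
\end{abstract}
\maketitle

\section{Introduction}
A map from a curve $C$ to $\Sym^dX$ consists of a cover $C'\to C$ of degree $d$ and a map $C'\to X$. The Gromov-Witten theory of $\Sym^dX$ is therefore built from that of $X$ and from the \emph{Hurwitz correspondences}
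\begin{equation}\label{eq:Corr}
\Mbar_{h,m}\xleftarrow{\ \phi\ }\cH\xrightarrow{\ \delta\ }\Mbar_{g,n},
\end{equation}
where $\cH$ is a space of admissible covers, $\phi$ remembers $C'$, and $\delta$ remembers $C$. Costello \cite{Cos} used this to recover higher genus invariants of $X$ from genus-zero invariants of its symmetric products. In the other direction, Silversmith \cite{Sil} reduced the invariants of $\Sym^d\P^r$ to Hurwitz-Hodge integrals by localization. He also found a genus-zero mirror formula, valid to first order in the twisted sectors and conditional on two combinatorial identities. The case of $\Sym^d\C^2$ was solved in all genera by Pandharipande-Tseng \cite{PT}.

The first half of this paper concerns the general structure behind such calculations. To a cohomological field theory (CohFT) $\Omega$ and a finite group $G$ acting on a finite set $D$, we attach a CohFT $\Omega^G$. If $\Omega$ is the theory of a smooth projective variety $X$, then $\Omega^G$ is the theory of $[X^D/G]$.

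\medskip
\noindent\textbf{Theorem \ref{thm:Commute}.} \emph{For every CohFT $\Omega$ and every element $R(z)$ of Givental's group, we have $(R.\Omega)^G=R^G.\Omega^G$. Here $R^G$ acts on the sector of $\gamma\in G$ by $\bigotimes_cR(z/|c|)$, where $c$ runs over the cycles of $\gamma$ on $D$.}
\medskip

When $X$ has semisimple quantum cohomology, this expresses all Gromov-Witten classes of $\Sym^dX$ in terms of Schur functions and the $R$-matrix of $X$ (Theorem \ref{thm:Sym}).

In the second half, we use Theorem \ref{thm:Commute} to study the correspondences \eqref{eq:Corr} themselves. Schmitt-van Zelm \cite{SvZ} and Lian \cite{Lian} showed that $\delta_*\phi^*$ takes tautological classes to tautological classes, by an explicit formula on decorated graphs. Every tautological relation in genus $h$ thus produces relations in genus $g$. For fixed $(g,n)$ there are infinitely many correspondences, with $h$ unbounded. Our main result is that Pixton's system of relations \cite{Pix,PPZ} is closed under all of them.

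\medskip
\noindent\textbf{Theorem \ref{thm:Pixton}.} \emph{Let $\cH$ be the space of connected admissible $G$-covers $E\to C$ of $n$-marked genus-$g$ curves, with any prescribed monodromies. Let $\phi$ remember $E$, or any finite list of quotients of $E$ by subgroups of $G$. Then $\delta_*\phi^*$ takes Pixton's relations to Pixton's relations.}
\medskip

There are three reasons to be interested in this statement.
\begin{itemize}
\item \emph{Pixton's relations are not complete} \cite{OAI}; see also \cite{CKPPPS}. The theorem would have been a consequence of completeness, and it survives. It shows that the additional relations cannot be derived from Pixton's through these correspondences.
\item \emph{It is not a formal property.} The kernel of the intersection pairing on tautological classes is also stable under gluing and forgetful maps, but it is not stable under Hurwitz correspondences (Remark \ref{rem:Gorenstein}).
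\item \emph{Relations on Hurwitz spaces.} Lian \cite{Lian} proposed studying the relations on $\cH$, starting from the pullbacks of Pixton's. The theorem says what these pullbacks imply on the moduli space of the target.
\end{itemize}

The closest earlier result is Janda's theorem \cite{Jan} that a generically semisimple, convergent CohFT yields only Pixton's relations. Clader-Janda \cite{CJ} applied it to the theory of $[\C/\mu_r]$, in order to prove Pixton's double ramification relations. We follow their strategy, with the following new steps.
\begin{enumerate}
\item We need a CohFT on the target curve that records relations on the source curve. This is $W^G$, where $W$ is Witten's $3$-spin class.
\item Every relation is zero in cohomology, so Theorem \ref{thm:Commute} must be refined to an identity of formal sums of graphs (Section \ref{sec:Formal}).
\item Janda's theorem requires deforming $W^G$ in all twisted sectors, where its potential is an unknown infinite series. We prove convergence by combining homogeneity with a theorem of Cotti \cite{Cot}.
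\item We must recover a single Hurwitz space, and relations supported on the boundary, from the sum over all covers (Section \ref{sec:Pixton}).
\end{enumerate}

\begin{rem}
Permutation orbifolds come from physics \cite{DMVV}. The degree-zero part of our construction appears in \cite{LS,FG,Kau}, and our moduli spaces are those of Jarvis-Kaufmann-Kimura \cite{JKK}. Proposition \ref{prop:GW} adapts arguments of Behrend \cite{Beh} and Costello \cite{Cos}. For $X=\C^r$, the rescaling $z\mapsto z/|c|$ is visible in the Bernoulli polynomial calculations of \cite{Sil,PT}. Detecting a class on open strata, as in Lemma \ref{lem:Values}, is an idea of Teleman \cite{Tel}.
\end{rem}

\begin{rem}
We do not prove the crepant resolution conjecture for $\Hilb^d(\P^2)$, which motivated \cite{Sil}; see \cite{Nes} for the exceptional curve classes. For $X$ not semisimple, our description of $\Sym^dX$ uses the Gromov-Witten \emph{classes} of $X$, not only their integrals. Finally, $\cH$ may be disconnected, and we do not know whether Theorem \ref{thm:Pixton} holds for each connected component separately.
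\end{rem}

\section{Notation, conventions, and background}
We work over $\C$. CohFTs may have coefficients in any $\Q$-algebra; in semisimple situations we extend scalars to an algebraically closed field. Koszul signs are implicit. We write $\pi$ for maps forgetting marked points. The classes $\kappa_k$ are defined using $\omega^{\log}$, so $\kappa_0=2g-2+n$.

\subsection{Cohomological field theories}\label{sec:CohFT}
Let $\xi:\cN_{g,n}\to\Mbar_{g,n}$ be the stack of curves with a chosen node and an ordering of its branches. The cotangent classes of the branches are $\psi,\psi'$. A CohFT on a state space $V$, with nondegenerate pairing $\eta$ and unit $\one$, is a system of $S_n$-equivariant maps $\Omega_{g,n}:V^{\otimes n}\to H^*(\Mbar_{g,n})$ such that
\[
\xi^*\Omega(v)=\Omega(v,\eta^{-1}),\qquad\pi^*\Omega(v)=\Omega(v,\one),\qquad\Omega_{0,3}(v,w,\one)=\eta(v,w).
\]
Here and below, $\Omega$ is extended to disconnected curves by taking the product over components. The \emph{shift} by a formal even vector $\tau$ is the CohFT $\Omega_\tau(v)=\sum_k\frac1{k!}\pi_*\Omega(v,\tau^{\otimes k})$.

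Givental's group consists of the even series $R(z)\in1+z\End(V)[[z]]$ with $R^*(-z)R(z)=1$. We use its unit-preserving action $R.\Omega$ \cite[Section 2]{PPZ}. The derivative of $e^{\epsilon r}.\Omega$ at $\epsilon=0$ is
\begin{equation}\label{eq:Infinitesimal}
(r.\Omega)(v)=-\sum_i\Omega(\ldots,r(\psi_i)v_i,\ldots)+\pi_*\Omega\big(v,\psi_{n+1}r(\psi_{n+1})\one\big)+\tfrac12\xi_*\Omega(v,K_r),
\end{equation}
where
\[
K_r=\frac{r(\psi)\otimes1+1\otimes r(\psi')}{\psi+\psi'}\,\eta^{-1}.
\]

The degree-zero part $\omega$ of $\Omega$ makes $V$ a Frobenius algebra. We call $\Omega$ \emph{semisimple} if $V$ has a basis of orthogonal idempotents $\varepsilon_a$, $a\in A$. Put $\theta_a=\eta(\varepsilon_a,\varepsilon_a)$ and $e_a=\theta_a^{-1/2}\varepsilon_a$. Then $\omega$ is the direct sum over $a$ of the theories $\omega_{g,n}(e_a,\ldots,e_a)=\theta_a^{1-g-n/2}$.

\begin{thm}[\cite{Tel}]\label{thm:Teleman}
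If $\Omega$ is semisimple, then $\Omega=R.\omega$ for a unique $R$.
\end{thm}

\subsection{Admissible covers}\label{sec:Covers}
Let $G$ be a finite group and $\bg\in G^n$. We write $|\gamma|$ for the order of $\gamma$. The stack $\Mbar^G_{g,n}(\bg)$ parametrizes admissible $G$-covers $E\to C$ of stable curves $(C,p_1,\ldots,p_n)$, with a point $\tilde p_i\in E$ over $p_i$ at which the monodromy is $\gamma_i$ \cite{ACV,JKK}. It is smooth and proper, and $\delta:\Mbar^G_{g,n}(\bg)\to\Mbar_{g,n}$ is flat and quasi-finite. We allow $E$ to be disconnected, and write $\cH^G_{g,n}(\bg)$ for the open and closed locus where it is connected. Set
\[
\delta_!:=\Big(\prod_{i=1}^n\frac{|\gamma_i|}{|G|}\Big)\delta_*.
\]
The factor compensates for the choice of the points $\tilde p_i$.

Given a finite $G$-set $D$, put $C'=(E\times D)/G$. Its points over $p_i$ are labeled by the set $D/\gamma_i$ of cycles of $\gamma_i$, and the ramification index at $c\in D/\gamma_i$ is $|c|$. Marking all of these points defines
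\[
\phi:\Mbar^G_{g,n}(\bg)\to\Mbar',
\]
where $\Mbar'$ is the stack of possibly disconnected stable curves. We use three standard facts.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C:psi} $\omega_{C'}^{\log}$ is the pullback of $\omega_C^{\log}$. Hence on a subcurve of $C'$ of degree $m$ over $C$, we have $\phi^*\kappa_k=m\kappa_k$ for $k\ge0$. Also $\phi^*\psi_c=\psi_i/|c|$ for $c\in D/\gamma_i$.
\item\label{C:node} Suppose a node of $C$ has monodromy $\gamma$. The smoothing parameter $s$ of a node of $E$ above it is a local coordinate on $\Mbar^G_{g,n}(\bg)$. The node of $C$ has smoothing parameter $s^{|\gamma|}$, and the node $c\in D/\gamma$ of $C'$ has smoothing parameter $s^{|\gamma|/|c|}$.
\item\label{C:glue} Let $\cN^G(\gamma)$ parametrize pointed covers of the cut curves of $\cN_{g,n}$, with monodromies $\gamma,\gamma^{-1}$ at the two new points. There is a gluing map $\gl:\cN^G(\gamma)\to\Mbar^G_{g,n}(\bg)$. It identifies $\bigsqcup_\gamma\cN^G(\gamma)$ with the stack of covers with a chosen oriented node of $E$. This stack is \'etale of degree $|G|/|\gamma|$ over the stack of covers with a chosen oriented node of $C$.
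\end{enumerate}

\subsection{Strata algebras}\label{sec:Strata}
For a stable graph $\Gamma$, let $A_\Gamma$ be the polynomial ring in symbols $\psi_h$, for half-edges and legs $h$, and $\kappa_{k,v}$, for vertices $v$ and $k\ge1$. The \emph{strata algebra} $\cS_{g,n}$ is the sum over $\Gamma$ of the $\Aut(\Gamma)$-coinvariants of $A_\Gamma$. We allow series that are finite in each degree. The element $[\Gamma,\alpha]$ represents the class $\xi_{\Gamma*}\alpha$, where $\xi_\Gamma:\Mbar_\Gamma=\prod_v\Mbar_{g_v,n_v}\to\Mbar_{g,n}$. Inserting graphs into vertices defines $\xi_{\Gamma*}:\bigotimes_v\cS_{g_v,n_v}\to\cS_{g,n}$.

A \emph{dimension relation} is an element $[\Gamma,\alpha]$ where the monomial $\alpha$ has degree greater than $3g_v-3+n_v$ at some vertex. The usual strata algebra \cite{GP,PPZ} is the quotient by these.

Let $\Omega=R.\omega$ be semisimple. Let $u(z)$ be a $V$-valued series that depends on formal parameters and equals $\one$ when they vanish. Define $b_a(z)=\sum_{k\ge0}b_{a,k}z^k$ by
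\[
R(z)^{-1}u(z)=\sum_ae^{-b_a(z)}\varepsilon_a.
\]
Let $\omega^u_{g,n}$ be the tensor obtained from $\omega_{g,n}$ by multiplying its $a$th summand by $\exp(\sum_{k\ge0}b_{a,k}\kappa_k)$. We put
\begin{equation}\label{eq:GraphSum}
\widehat\Omega[u](v_1,\ldots,v_n):=\sum_\Gamma\frac{[\Gamma,\alpha_\Gamma]}{|\Aut\Gamma|}\in\cS_{g,n}.
\end{equation}
Here $\alpha_\Gamma$ is the contraction of $\omega^u$ at the vertices, $R(\psi_i)^{-1}v_i$ at the legs, and
\[
\frac{\eta^{-1}-\big(R(\psi)^{-1}\otimes R(\psi')^{-1}\big)\eta^{-1}}{\psi+\psi'}
\]
at the edges. Then $\widehat\Omega:=\widehat\Omega[\one]$ is Givental's graph sum for $R.\omega$. For general $u$, set $T(z)=z(\one-u(z))$. Modulo dimension relations,
\begin{equation}\label{eq:Translate}
\widehat\Omega[u](v)=\sum_{k\ge0}\frac1{k!}\pi_*\widehat\Omega\big(v,T(\psi_{n+1}),\ldots,T(\psi_{n+k})\big).
\end{equation}
Indeed, each forgotten point carries a factor of $\psi$, so graphs with a vertex that becomes unstable are dimension relations. At the other vertices one uses the standard identity $\sum_k\frac1{k!}\pi_*\prod_{j=1}^k\psi_{n+j}(1-e^{-b(\psi_{n+j})})=\exp(\sum b_k\kappa_k)$. See \cite[Sections 2 and 3]{PPZ}.

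\subsection{Pixton's relations}\label{sec:PixtonDef}
Witten's $3$-spin class $W$ is a CohFT with basis $\one=x^0$ and $x=x^1$. The class $W_{g,n}(x^{a_1},\ldots,x^{a_n})$ has complex degree $(g-1+\sum a_i)/3$. The shift $W_t:=W_{tx}$ is polynomial in $t$, and is semisimple exactly when $t\ne0$. The coefficients of $\widehat W_t$ are Laurent monomials in $t$, so its terms with negative exponent are relations. For $W$ we always take
\[
u(z)=\one+\sum_{k\ge0}z^k(s_k\one+s_k'x),
\]
with $s_k,s_k'$ formal parameters. A \emph{basic relation} is the coefficient in $\widehat W_t[u](v)$ of a negative power of $t$ times a monomial in these parameters.

Let $\cP_{g,n}\subseteq\cS_{g,n}$ be the span of Pixton's relations and the dimension relations. We use the following description \cite{Pix}, \cite[Section 3]{PPZ}, \cite[Section 3.3]{Jan}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P:span} $\cP$ is spanned by the dimension relations and the elements $\xi_{\Gamma*}(\alpha\cdot\mathcal R)$, where $\alpha\in A_\Gamma$ and $\mathcal R$ is a basic relation at one vertex.
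\item\label{P:stable} $\cP$ is a system of ideals, stable under pushforward by gluing and forgetful maps.
\end{enumerate}

A CohFT over $\C$ is \emph{convergent} if all classes of $\Omega_\tau$ converge for $\tau$ in a single connected neighborhood $U$ of $0\in V$.

\begin{thm}[{\cite[Theorem 3.3.6]{Jan}}]\label{thm:Janda}
Let $\Omega$ be convergent, and semisimple at some but not all points of $U$. Then the function $\tau\mapsto\widehat{\Omega_\tau}(v)\in\cS_{g,n}/\cP_{g,n}$, defined on the semisimple locus, extends holomorphically to $U$.
\end{thm}

\begin{thm}[\cite{Cot}]\label{thm:Cotti}
A formal Frobenius manifold over $\C$, with unit and Euler field, whose algebra at the origin is semisimple, has a convergent potential. The eigenvalues of multiplication by the Euler field need not be distinct.
\end{thm}

\section{Permutation orbifolds of a CohFT}
In this section we construct $\Omega^G$ and identify it in the geometric case. Fix $G$ and $D$; we omit $D$ from the notation.

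\subsection{Definition and axioms}
Set $V_\gamma=V^{\otimes D/\gamma}$. Since $\gamma$ and $\gamma^{-1}$ have the same cycles, $\eta$ induces a pairing $\eta_\gamma$ of $V_\gamma$ with $V_{\gamma^{-1}}$. For $w\in V$, write
\[
w^D=\sum_{j\in D}\one\otimes\cdots\otimes w\otimes\cdots\otimes\one\in V_1,
\]
with $w$ in position $j$.

\begin{Def}
The state space of $\Omega^G$ is $(\bigoplus_\gamma V_\gamma)^G$, with pairing $\eta^G=\frac1{|G|}\sum_\gamma\eta_\gamma$ and unit $\one^{\otimes D}$. Its classes are
\begin{equation}\label{eq:Def}
\Omega^G_{g,n}(v_1,\ldots,v_n)=\sum_{\bg\in G^n}\delta_!\phi^*\Omega(v_{1,\gamma_1},\ldots,v_{n,\gamma_n}).
\end{equation}
\end{Def}

Formula \eqref{eq:Def} makes sense for arbitrary $v_i\in\bigoplus_\gamma V_\gamma$. Moving $\tilde p_i$ by an element of $G$ shows that it depends only on the $G$-averages of the $v_i$. In particular, inserting $(\eta^G)^{-1}$ has the same effect as inserting $|G|\sum_\gamma\eta_\gamma^{-1}$.

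Write $\xi':\cN'\to\Mbar'$ for the stack of curves with an oriented node. Each $c\in D/\gamma$ gives a map $\phi_c:\cN^G(\gamma)\to\cN'$, which selects the node $c$ of $C'$.

\begin{lem}\label{lem:Exchange}
For classes $\alpha$ on $\Mbar^G_{g,n}(\bg)$ and $\alpha'$ on $\cN'$, for $w\in V$, and for $k\ge0$,
\begin{align}
\xi^*\delta_!\alpha&=|G|\sum_\gamma\delta_!\gl^*\alpha,\label{eq:ExA}\\
\delta_!\phi^*\xi'_*\alpha'&=|G|\sum_\gamma\sum_{c\in D/\gamma}\frac1{|c|}\,\xi_*\delta_!\phi_c^*\alpha',\label{eq:ExB}\\
\delta_!\phi^*\pi_*\Omega(v,\psi^kw)&=\pi_*\big(\psi_{n+1}^k\,\delta_!\phi^*\Omega(v,w^D)\big).\label{eq:ExC}
\end{align}
\end{lem}
\begin{proof}
By \ref{C:node}, a branch of the boundary of $\Mbar_{g,n}$ pulls back under $\delta$ with multiplicity $|\gamma|$. Dividing by the degree in \ref{C:glue} gives $\xi^*\delta_*\alpha=\sum_\gamma\frac{|\gamma|^2}{|G|}\delta_*\gl^*\alpha$. In the same way, the branch $c$ pulls back under $\phi$ with multiplicity $|\gamma|/|c|$, so
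\[
\phi^*\xi'_*\alpha'=\sum_{\gamma,c}\frac{|\gamma|^2}{|G|\,|c|}\gl_*\phi_c^*\alpha'.
\]
On $\cN^G(\gamma)$, the two new points contribute a factor $|\gamma|^2/|G|^2$ to $\delta_!$. This proves \eqref{eq:ExA} and \eqref{eq:ExB}.

By base change, $\phi^*\pi_*$ is computed on the universal curve $\mathcal C'$ over $\Mbar^G_{g,n}(\bg)$. Consider
\[
\Mbar^G_{g,n+1}(\bg,1)\times D\to\mathcal C',\qquad(E,j)\mapsto[\tilde p_{n+1},j].
\]
This map is proper and generically finite of degree $|G|$. It pulls $\psi$ back to $\psi_{n+1}$, by \ref{C:psi}. By the unit axiom, it pulls $\Omega(v,w)$ back to the summand of $\phi^*\Omega(v,w^D)$ indexed by $j$. The new point contributes $1/|G|$ to $\delta_!$, and \eqref{eq:ExC} follows.
\end{proof}

\begin{prop}
$\Omega^G$ is a CohFT.
\end{prop}
\begin{proof}
Equivariance is clear. The gluing axiom for $\Omega$, applied at all the nodes $c\in D/\gamma$, gives $\gl^*\phi^*\Omega(v)=\phi^*\Omega(v,\eta_\gamma^{-1})$. So \eqref{eq:ExA} is the gluing axiom for $\Omega^G$.

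The class $\phi^*\Omega(v,\one^{\otimes D})$ is pulled back from $\Mbar^G_{g,n}(\bg)$. The stack $\Mbar^G_{g,n+1}(\bg,1)$ has degree $|G|$ over $\Mbar^G_{g,n}(\bg)\times_{\Mbar_{g,n}}\Mbar_{g,n+1}$. This gives $\Omega^G(v,\one^{\otimes D})=\pi^*\Omega^G(v)$.

Finally, there is one cover of $\P^1$ branched over at most two given points for each conjugacy class $[\gamma]$. Its automorphism group is the centralizer of $\gamma$, and $C'$ has one rational component for each cycle. Hence $\Omega^G_{0,3}(v,v',\one^{\otimes D})=\eta^G(v,v')$.
\end{proof}

\subsection{Comparison with orbifold Gromov-Witten theory}
Let $X$ be a smooth projective variety, with Gromov-Witten CohFT $\Omega^X$. The Chen-Ruan cohomology of $[X^D/G]$ is the state space of $(\Omega^X)^G$. We normalize orbifold classes as in \cite{AGV}. A $G$-equivariant map $E\to X^D$ is the same as a map $f':C'\to X$, and we count it with the Novikov monomial $Q^\beta$, where $\beta=f'_*[C']$.

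\begin{prop}\label{prop:GW}
The Gromov-Witten CohFT of $[X^D/G]$ is $(\Omega^X)^G$.
\end{prop}
\begin{proof}
Fix $\beta$ and $\bg$. Let $\mathcal K$ be the stack of stable maps to $[X^D/G]$ together with points $\tilde p_i$ of monodromy $\gamma_i$. Since $\delta_!$ compensates for these choices, it suffices to show that $[\mathcal K]^{\vir}$ pushes forward to $\phi^![\Mbar'(X,\beta)]^{\vir}$ on
\[
\mathcal L:=\Mbar^G_{g,n}(\bg)\times_{\Mbar'}\Mbar'(X,\beta).
\]

Following \cite{Cos}, let $\mathfrak M'$ be the stack of prestable curves whose components are weighted by effective classes, with total weight $\beta$, and with no unstable component of weight zero. Put $\mathfrak L=\Mbar^G_{g,n}(\bg)\times_{\Mbar'}\mathfrak M'$. Stabilization $\mathfrak M'\to\Mbar'$ is flat. Thus $\phi^![\Mbar'(X,\beta)]^{\vir}$ is the virtual class of $\mathcal L$ relative to $\mathfrak L$. Flatness also shows that smooth curves are dense in $\mathfrak L$.

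Let $\mathfrak K$ be the smooth stack of pointed admissible covers of prestable curves $C$, with weights on the components of $C'$, such that every unstable component of $C$ lies under a component of nonzero weight. By \ref{C:psi}, a component of $C'$ is unstable exactly when its image is. So there is a map $\mathfrak K\to\mathfrak L$, which stabilizes the cover and, separately, contracts unstable components of $C'$ of weight zero. We have $\mathcal K=\mathfrak K\times_{\mathfrak L}\mathcal L$. The obstruction theory of $\mathcal K$ over $\mathfrak K$ is given by $R\Gamma(C',f'^*T_X)$. It is pulled back from $\mathcal L$, since contracting rational trees on which $f'$ is constant does not change this complex.

Above any unstable component of $C$, some component of $C'$ survives the contraction. This has two consequences. First, $\mathfrak K\to\mathfrak L$ is injective on infinitesimal automorphisms, hence of Deligne-Mumford type. Second, the preimage of the locus of smooth curves is the locus of smooth curves. There the map is an isomorphism, so it has pure degree one.

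Costello's pushforward formula, as corrected in \cite[Theorem 1.1]{HW}, applies to a map of Deligne-Mumford type and pure degree one between Artin stacks of the same pure dimension. It states that a proper base change to Deligne-Mumford stacks, with the pulled-back obstruction theory, preserves virtual classes under pushforward. Since $\mathcal K\to\mathcal L$ is proper, we are done.
\end{proof}

\section{The action of Givental's group}
Define operators on $V_\gamma$ by
\[
R^G(z)=\bigotimes_{c\in D/\gamma}R(z/|c|),\qquad r^G(z)=\sum_{c\in D/\gamma}r(z/|c|)_c,
\]
where the subscript indicates the tensor factor acted on. They commute with $G$. The map $R\mapsto R^G$ is a homomorphism of Givental groups, with derivative $r\mapsto r^G$.

\begin{thm}\label{thm:Commute}
For every CohFT $\Omega$, every $R$, and every formal $\tau$,
\[
(R.\Omega)^G=R^G.\Omega^G\qquad\text{and}\qquad(\Omega_\tau)^G=(\Omega^G)_{\tau^D}.
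\]
\end{thm}
\begin{proof}
We first show that the derivative of $(e^{\epsilon r}.\Omega)^G$ at $\epsilon=0$ is $r^G.\Omega^G$. By the Leibniz rule, \eqref{eq:Infinitesimal} also holds for disconnected curves. We apply $\delta_!\phi^*$ to each of its three terms.

By \ref{C:psi}, the marked points over $p_i$ contribute $-\sum_cr(\psi_i/|c|)_c=-r^G(\psi_i)$. This is the first term of $r^G.\Omega^G$. The second term follows from \eqref{eq:ExC}, since $r^G(z)\one^{\otimes D}=(r(z)\one)^D$.

For the third term, apply \eqref{eq:ExB} to $\alpha'=\Omega(v,K_r)$. In $\phi_c^*\alpha'$, the node $c$ carries $K_r(\psi/|c|,\psi'/|c|)$. By the gluing axiom, the other nodes over the same node of $C$ carry $\eta^{-1}$. Rescaling the denominator of $K_r$ produces a factor $|c|$, which cancels the factor $1/|c|$ in \eqref{eq:ExB}. After summing over $c$ and $\gamma$, the insertion at the node is
\[
\frac{r^G(\psi)\otimes1+1\otimes r^G(\psi')}{\psi+\psi'}\cdot|G|\sum_\gamma\eta_\gamma^{-1}.
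\]
This has the same effect as $K_{r^G}$, as required.

Now write $R=e^r$. Apply the above to the CohFT $e^{\epsilon r}.\Omega$. We find that $(e^{\epsilon r}.\Omega)^G$ solves the equation $dF/d\epsilon=r^G.F$ with $F(0)=\Omega^G$. So does $e^{\epsilon r^G}.\Omega^G$. A formal solution is unique, and each class of either solution is polynomial in $\epsilon$. Setting $\epsilon=1$ proves the first identity.

The second is proved in the same way. By \eqref{eq:ExC} with $k=0$, both $(\Omega_{\epsilon\tau})^G$ and $(\Omega^G)_{\epsilon\tau^D}$ solve $dF/d\epsilon=\pi_*F(\,\cdot\,,\tau^D)$.
\end{proof}

\section{The semisimple case and the classes of \texorpdfstring{$\Sym^dX$}{Sym X}}
Suppose $\omega$ is semisimple, with notation as in Section \ref{sec:CohFT}. For a coloring $f\in A^D$, let $G_f$ be its stabilizer, and put $\theta_f=\prod_{j\in D}\theta_{f(j)}$ and $\varepsilon_f=\bigotimes_j\varepsilon_{f(j)}$.

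\begin{lem}\label{lem:TQFT}
The theory $\omega^G$ is a direct sum of blocks indexed by the orbits $[f]\in A^D/G$. The unit of the block $[f]$ is $\sum_{f'\in[f]}\varepsilon_{f'}$. This block is semisimple, with one idempotent for each irreducible representation $\rho$ of $G_f$, of norm $\theta_f(\dim\rho/|G_f|)^2$.
\end{lem}
\begin{proof}
The space $V_\gamma$ has the basis $\bigotimes_ce_{f(c)}$, where $f$ runs over the colorings fixed by $\gamma$. Take $C$ smooth. In this basis, $\phi^*\omega$ is a sum over the colorings of the components of $C'$ that agree with the insertions. Such a coloring is an equivariant, locally constant map $E\to A^D$, and its image is an orbit $[f]$.

A component of color $a$ has weight $\theta_a^{\chi/2}$, where $\chi$ is its Euler characteristic with the marked points removed. Since $\chi$ is multiplicative in unramified covers, the total weight is $\theta_f^{1-g-n/2}$. Hence $\omega^G$ is the theory of $[A^D/G]=\bigsqcup_{[f]}BG_f$, with the summand $[f]$ multiplied by $\theta_f^{1-g-n/2}$.

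By the Frobenius formula \cite{JK}, the theory of $BG_f$ is diagonal in the orthonormal basis of irreducible characters, with values $(\dim\rho/|G_f|)^{2-2g-n}$. The lemma follows.
\end{proof}

Now take $G=S_d$ and $D=\{1,\ldots,d\}$. Consider symmetric functions in one alphabet for each $a\in A$, with power sums $p_k^a$. The Frobenius characteristic
\[
V_\gamma\ni\bigotimes_ce_{f(c)}\longmapsto\frac1{d!}\prod_cp_{|c|}^{f(c)}
\]
identifies the state space with the symmetric functions of degree $d$. It takes $\eta^G$ to the Hall pairing. It takes the characters in the proof above to the Schur functions $s_\lambda=\prod_as^a_{\lambda^a}$, indexed by multipartitions $\lambda=(\lambda^a)_{a\in A}$ of $d$.

\begin{thm}\label{thm:Sym}
Suppose $\Omega^X_\tau=R.\omega$ is semisimple. Let $R_{ab}(z)$ be the entries of $R$ in the basis $e_a$. Then the theory of $\Sym^dX$ is semisimple at $\tau^D$. In every genus and with arbitrary insertions, its classes there are given by the graph sum \eqref{eq:GraphSum}, with $u$ the unit and with the following data. The normalized idempotents are the $s_\lambda$, with
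\[
\theta_\lambda=\prod_a\theta_a^{|\lambda^a|}\Big(\frac{\dim\lambda^a}{|\lambda^a|!}\Big)^2,
\]
and the $R$-matrix is determined by
\[
\sum_{d\ge0}\sum_{|\lambda|=|\mu|=d}R_{\lambda\mu}(z)\,s_\lambda\otimes s_\mu=\exp\Big(\sum_{k\ge1}\frac1k\sum_{a,b}R_{ab}(z/k)\,p_k^a\otimes p_k^b\Big).
\]
\end{thm}
\begin{proof}
By Proposition \ref{prop:GW} and Theorem \ref{thm:Commute}, the theory is $R^G.\omega^G$. Lemma \ref{lem:TQFT} gives the idempotents and their norms. The operator $R^G$ is the degree-$d$ part of the ring automorphism $p_k^b\mapsto\sum_aR_{ab}(z/k)p_k^a$. Apply this automorphism to the first factor in the Cauchy identity $\sum s_\lambda\otimes s_\lambda=\exp(\sum_{k,b}\frac1kp_k^b\otimes p_k^b)$.
\end{proof}

For $X=\P^r$ one may take $\tau=0$, and $R$ is given by the stationary phase expansion of the mirror integrals \cite{Giv}. The resulting formula for $\Sym^d\P^r$ involves no Hurwitz-Hodge integrals.

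\section{Hurwitz correspondences on strata algebras}\label{sec:Formal}
The goal of this section is to lift $\delta_*\phi^*$, and the semisimple case of Theorem \ref{thm:Commute}, to $\cS$.

\subsection{Values of a formal class}
Let $y$ be a stable curve with dual graph $\Gamma_y$. A point of $\xi_\Gamma^{-1}(y)$ is a \emph{$\Gamma$-structure} on $y$, that is, a contraction $\Gamma_y\to\Gamma$. It induces a map $A_\Gamma\to A_{\Gamma_y}$, written $\alpha\mapsto\alpha|_y$, which sends $\kappa_{k,v}$ to $\sum_{w\mapsto v}\kappa_{k,w}$. Define the \emph{value} of a formal class at $y$ by
\[
[\Gamma,\alpha](y):=\sum_{\xi_\Gamma^{-1}(y)}\alpha|_y\prod_{e\in E(\Gamma)}(-\psi_e-\psi_e')\in A_{\Gamma_y}.
\]
The same formula gives the values of $\xi_{\Gamma*}F$ for any $F\in\bigotimes_v\cS_{g_v,n_v}$, with $\alpha|_y$ replaced by the value of $F$.

\begin{lem}\label{lem:Values}
\begin{enumerate}[label=(\roman*)]
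\item An element of $\cS_{g,n}$ is determined by its values.
\item The value of $\widehat\Omega[u](v)$ at a smooth curve is $\omega^u(R(\psi_1)^{-1}v_1,\ldots,R(\psi_n)^{-1}v_n)$. Its value at a nodal curve is obtained from its values at the components of the normalization by inserting $\eta^{-1}$ at each node.
\end{enumerate}
\end{lem}
\begin{proof}
Given a nonzero element, choose a nonzero summand $[\Gamma,\alpha]$ with as few edges as possible. We may take $\alpha$ to be $\Aut(\Gamma)$-invariant. If $\Gamma_y=\Gamma$, the value at $y$ is $|\Aut\Gamma|\,\alpha\prod_e(-\psi_e-\psi_e')$. This is nonzero, which proves (i).

For (ii), the value of \eqref{eq:GraphSum} at $y$ is a sum over the sets of edges of $\Gamma_y$ to be contracted. The classes $\kappa_k$ are additive over vertices, so $\omega^u$ splits along a contracted edge with insertion $\eta^{-1}$. An edge that is kept has insertion $(R(\psi)^{-1}\otimes R(\psi')^{-1})\eta^{-1}-\eta^{-1}$. The two options add up to $(R(\psi)^{-1}\otimes R(\psi')^{-1})\eta^{-1}$.
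\end{proof}

We define $\phi^*$ and $\delta_*$ on values. If $E$ is a pointed cover of $y$, then $(\phi^*F)(E)\in A_{\Gamma_y}$ is obtained from $F(C')$ by the substitutions \ref{C:psi}, at every vertex, half-edge and leg. If $F$ assigns an element of $A_{\Gamma_y}$ to each pointed cover of $y$, put
\[
(\delta_*F)(y)=\sum_E\frac{\prod_e|\gamma_e|}{|\Aut(E/y)|}F(E).
\]
Here $E$ runs over isomorphism classes, and $\gamma_e$ is the monodromy at the node $e$ of $y$. By \ref{C:node} the weights are the local degrees of $\delta$. In particular $\delta_*1=\deg\delta$.

\subsection{The Hurwitz operator}
Let $\cH=\cH^G_{g,n}(\bg)$. The connected components of $C'$ now correspond to the orbits of $G$ on $D$. So $\phi$ maps $\cH$ to a product $\prod_o\Mbar_{h_o,m_o}$. Write $\cS'=\bigotimes_o\cS_{h_o,m_o}$, and let $\cP'\subseteq\cS'$ be spanned by the tensors with at least one factor in $\cP$.

Fix a stable graph $\Gamma'$ for this product. Consider the smooth stack $Z(\Gamma')$ of covers in $\cH$ with a $\Gamma'$-structure on $C'$. The nodes selected by $\Gamma'$ lie over certain nodes of $C$. These cut $C$ into pieces $C_v$, the vertices of a graph $\Gamma$. Choose labels for $\Gamma$, a connected component $E_v$ of the cover of each $C_v$, and a point of $E_v$ over each marked point of $C_v$. Let $G_v$ be the stabilizer of $E_v$.

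After these choices, the original pointed cover and its $\Gamma'$-structure are recovered from the $E_v$ and finitely many discrete data. Any other connected $G_v$-covers with the same monodromies can be glued using the same data. Thus we obtain finitely many finite \'etale maps to $Z(\Gamma')$, with domains
\[
Z_j=\prod_{v\in V(\Gamma_j)}\cH^{G_v}_{g_v,n_v}(\bg_v).
\]
Compare \cite[Proposition 4.3]{SvZ}. The number of choices depends only on the discrete data; call its reciprocal $c_j$. There are maps $\phi_j:Z_j\to\Mbar_{\Gamma'}$ and $\delta_j:Z_j\to\Mbar_{\Gamma_j}$. Put
\[
N_j=\frac{\prod_{e'\in E(\Gamma')}\phi_j^*(-\psi_{e'}-\psi'_{e'})}{\prod_{e\in E(\Gamma_j)}(-\psi_e-\psi'_e)/|\gamma_e|}.
\]
This lies in $A_{\Gamma_j}$, since every $e$ lies under some $e'$.

\begin{lem}\label{lem:Hurwitz}
For any formal class $F$ on $\Mbar_{\Gamma'}$, the identity
\begin{equation}\label{eq:Hurwitz}
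\delta_*\phi^*\xi_{\Gamma'*}F=\sum_jc_j\,\xi_{\Gamma_j*}\big(N_j\cdot\delta_{j*}\phi_j^*F\big)
\end{equation}
holds both for values and in cohomology. There is a unique linear map $\Hur:\cS'\to\cS_{g,n}$ that induces $\delta_*\phi^*$ on values, and it also induces $\delta_*\phi^*$ in cohomology.
\end{lem}
\begin{proof}
At $y$, both sides are sums over the groupoid of covers of $y$ with a $\Gamma'$-structure on $C'$. The factors $c_j$ remove the auxiliary choices. On the right, the factors $-\psi_e-\psi_e'$ coming from $\xi_{\Gamma_j*}$ cancel those in the denominator of $N_j$. The remaining factors $|\gamma_e|$ turn the weight for $\delta_{j*}$ into the weight for $\delta_*$. So the summands agree.

In cohomology, \eqref{eq:Hurwitz} is the excess intersection formula. A branch of $\Mbar_{\Gamma'}$ is cut out by the smoothing parameters of the nodes $e'$. By \ref{C:node}, these pull back to powers $s_e^{m_{e'}}$ of the coordinates $s_e$ cutting out $Z(\Gamma')$. The normal line in the direction $s_e$ has class $\nu_e=(-\psi_e-\psi_e')/|\gamma_e|$. Hence the multiplicity times the excess class is $\prod_{e'}m_{e'}\nu_e\big/\prod_e\nu_e=N_j$.

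If $F\in A_{\Gamma'}$, then $\phi_j^*F\in A_{\Gamma_j}$, and $\delta_{j*}$ multiplies it by $\deg\delta_j$. The right side of \eqref{eq:Hurwitz} is then an element of $\cS_{g,n}$, which we take as $\Hur[\Gamma',F]$. By Lemma \ref{lem:Values}(i), $\Hur$ is well defined and unique.
\end{proof}

The operator $\Hur$ is the formula of \cite{SvZ,Lian}, read in the strata algebra. We now return to covers that may be disconnected.

\begin{prop}\label{prop:Formal}
Let $\Omega=R.\omega$ be semisimple, and let $w_i\in V_{\gamma_i}$ have $G$-average $\bar w_i$. On $\Mbar^G_{g,n}(\bg)$ we have an equality of values
\[
\delta_!\phi^*\widehat\Omega[u](w_1,\ldots,w_n)=\widehat{\Omega^G}[u^{\otimes D}](\bar w_1,\ldots,\bar w_n).
\]
\end{prop}
\begin{proof}
By Theorem \ref{thm:Commute} and Lemma \ref{lem:TQFT}, $\Omega^G$ is semisimple with $R$-matrix $R^G$.

Suppose first that $y$ is smooth. By Lemma \ref{lem:Values}(ii) and \ref{C:psi}, the marked points over $p_i$ together contribute $R^G(\psi_i)^{-1}w_i$ to the left side. Sum over colorings of $C'$ as in Lemma \ref{lem:TQFT}. For a coloring of type $[f]$, the part of $C'$ of color $a$ has degree $|f^{-1}(a)|$ over $C$. So the $\kappa$ classes contribute $\exp(\sum_{k\ge0}b_{f,k}\kappa_k)$, where $b_f=\sum_{j\in D}b_{f(j)}$. On the other hand,
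\[
R^G(z)^{-1}u(z)^{\otimes D}=\big(R(z)^{-1}u(z)\big)^{\otimes D}=\sum_{f\in A^D}e^{-b_f(z)}\varepsilon_f.
\]
By Lemma \ref{lem:TQFT}, every idempotent of the block $[f]$ has coefficient $e^{-b_f(z)}$ here. Thus the right side has the same $\kappa$ factor, and the values agree.

Now suppose $y$ has a node. By \ref{C:glue}, the weighted sum over covers of $y$ is $\sum_\gamma|\gamma|^2/|G|$ times the weighted sum over pointed covers of the cut curve. That is, \eqref{eq:ExA} holds for values. Together with Lemma \ref{lem:Values}(ii), this shows that the left side is obtained from its value at the cut curve by inserting $|G|\sum_\gamma\eta_\gamma^{-1}$. The right side is obtained by inserting $(\eta^G)^{-1}$, which is the $G$-average of this tensor in each factor. We conclude by induction on the number of nodes.
\end{proof}

\section{Stability of Pixton's relations}\label{sec:Pixton}
We can now prove the main theorem.

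\begin{thm}\label{thm:Pixton}
For every finite group $G$, every finite $G$-set $D$, every stable $(g,n)$, and every $\bg\in G^n$, the Hurwitz operator of $\cH^G_{g,n}(\bg)$ satisfies
\[
\Hur(\cP')\subseteq\cP_{g,n}.
\]
\end{thm}

The statement in the introduction is the case $D=\bigsqcup_iG/H_i$. We begin with two lemmas about $W^G$.

\begin{lem}\label{lem:Converge}
If $D\ne\emptyset$, then $W^G$ is a convergent CohFT. It is semisimple at $tx^D$ for $t\ne0$, and is not semisimple at $0$.
\end{lem}
\begin{proof}
Give $\bigotimes_cx^{a_c}\in V_\gamma$ the degree
\[
q=\frac13\sum_ca_c+\frac16\big(|D|-|D/\gamma|\big).
\]
By Riemann-Hurwitz, $W^G_{g,n}(v_1,\ldots,v_n)$ has complex degree $\frac{|D|}3(g-1)+\sum_iq(v_i)$. So $W^G$ is homogeneous, and its Frobenius manifold has an Euler field. The nonzero vector $x^D$ has degree $1/3$, hence is nilpotent at the origin. By Theorem \ref{thm:Commute}, the shift of $W^G$ by $tx^D$ is $(W_t)^G$. This is semisimple for $t\ne0$ by Lemma \ref{lem:TQFT}.

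Write $\tau=tx^D+\sum_ly_lv_l$, where the $v_l$ complete $x^D$ to a homogeneous basis. Fix $(g,n)$, homogeneous insertions, and a linear functional on a single degree of $H^*(\Mbar_{g,n})$. This extracts a scalar power series from $(W^G)_\tau$. Each factor of $t$ lowers the cohomological degree by $2/3$. So the series has the form
\begin{equation}\label{eq:Series}
\sum_Ic_I\,t^{a(I)}y^I,
\end{equation}
with a single exponent $a(I)\ge0$ for each multi-index $I$.

In particular, we can recenter at the semisimple point $(t,y)=(1,0)$. By Theorem \ref{thm:Cotti}, the genus-zero potential converges on a polydisc about this point. We shrink the polydisc so that the algebra is semisimple on it. The $R$-matrix of the formal family satisfies the usual flatness equation \cite[Section 3.2]{Jan}. This equation gives the off-diagonal entries of each coefficient $R_k$ by differentiating $R_{k-1}$ in canonical coordinates, and then gives the diagonal entries by integrating closed one-forms. Thus all $R_k$ converge on the same polydisc. By Theorem \ref{thm:Teleman}, so do the classes in every genus; compare \cite{CI}.

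Setting $t=1$, we obtain $\rho>0$, independent of all choices, such that $\sum_I|c_I|\rho^{|I|}<\infty$. Since $a(I)\ge0$, the series \eqref{eq:Series} converges absolutely for $|t|\le1$ and $|y_l|\le\rho$.
\end{proof}

Call a Laurent polynomial in $t$, with coefficients in $\cS_{g,n}$, \emph{regular} if the coefficients of the negative powers lie in $\cP_{g,n}$. We apply this term coefficientwise to series in the parameters of $u$.

\begin{lem}\label{lem:Regular}
For all $G$, $D$, $\bg$, and all $w_i\in V_{\gamma_i}$ independent of $t$, the class $\Hur\big(\widehat W_t[u](w)\big)$ is regular.
\end{lem}
\begin{proof}
If $D=\emptyset$ the class is constant, so assume otherwise. Lemma \ref{lem:Converge} allows us to apply Theorem \ref{thm:Janda} to $W^G$. Restricting to the line $\tau=tx^D$, we find that the classes of $\widehat{(W_t)^G}$ are regular. The vector $u^{\otimes D}$ does not depend on $t$. So by \eqref{eq:Translate} and \ref{P:stable}, the classes of $\widehat{(W_t)^G}[u^{\otimes D}]$ are regular. By Proposition \ref{prop:Formal}, the sum over all covers
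\[
F_G(w):=\delta_*\phi^*\widehat W_t[u](w),
\]
taken on $\Mbar^G_{g,n}(\bg)$, is regular.

Let $F_G^\circ(w)$ be the contribution of the connected covers; this is the class in the statement. Given any cover, choose a connected component $E^\circ\subseteq E$, with stabilizer $H$. There are $[G:H]$ choices. For each $i$, there is a unique coset $g_iH$ with $g_i^{-1}\tilde p_i\in E^\circ$. Fix coset representatives once and for all. Then the pointed cover together with $E^\circ$ is equivalent to the data of $H$, the cosets, and a connected pointed $H$-cover with monodromies $g_i^{-1}\gamma_ig_i$. Moreover $C'=(E^\circ\times D)/H$. Hence
\[
F_G(w)=\sum_{H\subseteq G}\frac1{[G:H]}\sum_{(g_iH)}F_H^\circ(g_1^{-1}w_1,\ldots,g_n^{-1}w_n),
\]
where the inner sum is over cosets with $g_i^{-1}\gamma_ig_i\in H$. The term $H=G$ is $F_G^\circ(w)$. The lemma follows by induction on $|G|$.
\end{proof}

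\begin{proof}[Proof of Theorem \ref{thm:Pixton}]
We apply \eqref{eq:Hurwitz} to the two kinds of generators $\xi_{\Gamma'*}F$ in \ref{P:span}. In each case there is a distinguished vertex $v'$ of $\Gamma'$.

Fix $j$. Over $Z_j$, cut the subcurve $C'_{v'}$ at all its nodes that lie over edges of $\Gamma_j$. The part of the resulting curve that lies over $C_v$ is a union of connected components of $(E_v\times D)/G_v$. So it equals $(E_v\times D_v)/G_v$ for a $G_v$-stable subset $D_v\subseteq D$, which is determined by the discrete data and may be empty.

\medskip
\noindent\textbf{Dimension relations.} Suppose $F$ is a monomial whose factor at $v'$ has degree greater than $\dim\Mbar_{v'}$. This factor pulls back to a polynomial of the same degree, in the variables at the vertices $v$ with $D_v\ne\emptyset$. A connected cover of $C_v$ has genus at least $g_v$ and at least $n_v$ marked points. Cutting nodes lowers the dimension of the moduli space. Therefore
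\[
\dim\Mbar_{v'}\ge\sum_{D_v\ne\emptyset}\dim\Mbar_{g_v,n_v}.
\]
Every monomial of $\phi_j^*F$ thus exceeds the dimension at some vertex. So the $j$th term of \eqref{eq:Hurwitz} is a sum of dimension relations.

\medskip
\noindent\textbf{Basic relations.} Take $F=\alpha\cdot\widehat W_t[u](w)$, where $\alpha\in A_{\Gamma'}$ and the second factor is placed at $v'$. We must show that $\Hur(\xi_{\Gamma'*}F)$ is regular.

By Lemma \ref{lem:Values}(ii), cutting $C'_{v'}$ as above inserts copies of $\eta^{-1}$, which does not depend on $t$. Since $\delta_j$ is a product of target maps, $\delta_{j*}\phi_j^*F$ is a finite sum of terms
\[
\phi_j^*\alpha\cdot\bigotimes_{v\in V(\Gamma_j)}\Hur_v\big(\widehat W_t[u](w_v)\big).
\]
Here $\Hur_v$ is the Hurwitz operator for $(G_v,D_v,\bg_v)$, and the tensors $w_v$ do not depend on $t$. By Lemma \ref{lem:Values}(i), substituting this into \eqref{eq:Hurwitz} gives an identity in $\cS_{g,n}$.

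Each tensor factor is regular by Lemma \ref{lem:Regular}. A term with a negative power of $t$ has a negative power in at least one factor, and that factor lies in $\cP_{g_v,n_v}$. By \ref{P:stable}, multiplying by $N_j\phi_j^*\alpha\in A_{\Gamma_j}$ and applying $\xi_{\Gamma_j*}$ gives an element of $\cP_{g,n}$. This completes the proof.
\end{proof}

\begin{cor}
The Hurwitz operators descend to the quotients $\cS/\cP$. A relation obtained from Pixton's relations by any finite sequence of Hurwitz operators, products with tautological classes, and pushforwards along gluing and forgetful maps lies in $\cP$. In particular, the relation of \cite{OAI} cannot be obtained in this way.
\end{cor}
\begin{proof}
Combine Theorem \ref{thm:Pixton} with \ref{P:stable}. The relation of \cite{OAI} lies outside $\cP$.
\end{proof}

\begin{rem}\label{rem:Gorenstein}
The locus of bielliptic curves with ten pairs of conjugate points has a nontautological class in $H^{22}(\Mbar_{2,20})$ \cite{GP}, while $H^{24}(\Mbar_{2,20})$ is tautological \cite{PeT,Pet}. So some tautological class of degree $24$ pairs to zero with all tautological classes, but not with this locus. Its pullback to $\Mbar_{2,22}$ is still in the kernel of the tautological pairing. The correspondence of double covers takes it to a zero-cycle of nonzero degree on $\Mbar_{1,12}$. Thus Theorem \ref{thm:Pixton} is false if $\cP$ is replaced by the kernel of the pairing.
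\end{rem}

\end{document}
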